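\documentclass[10pt]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{introcor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem*{intrormk}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathrm{K}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cE}{\mathscr{E}}
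\newcommand{\cF}{\mathscr{F}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Perv}{\mathrm{Perv}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\lto}{\longrightarrow}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dR}{dR}
\DeclareMathOperator*{\colim}{colim}

\title{L-theory and the Hodge index theorem for singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Brasselet, Sch\"urmann and Yokura that the Goresky--MacPherson L-class of a compact complex algebraic variety equals its intersection Hirzebruch class at $y=1$. More generally, we prove a Hodge index theorem for polarised Hodge modules with coefficients in any topological vector bundle. The proof sheafifies the comparison between the K- and L-theory of $C^*$-algebras and combines it with d\'evissage, which yields an index formula for self-dual perverse sheaves along a normal crossing divisor. Finally, we answer a question of Land, Nikolaus and Schlichting by comparing the signature operator with the Sullivan--Ranicki orientation integrally.
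\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The signature of a smooth projective variety can be computed in two ways: from Poincar\'e duality, and, by the Hodge index theorem, as the Euler characteristic of the coherent sheaf $\bigoplus_p\Omega^p$. The first description belongs to L-theory and the second to K-theory. In this paper we compare the characteristic classes which refine them when the variety is singular.

Let $X$ be a compact complex algebraic variety of pure dimension. Duality for the intersection complex gives the L-class $L_*(X)\in H_*(X;\Q)$ of Goresky and MacPherson \cite{GM}. Saito's Hodge filtration on the same complex gives the intersection Hirzebruch class $IT_{y*}(X)$ of Brasselet, Sch\"urmann and Yokura, who conjectured that
\begin{equation}\label{eq:conj}
IT_{1*}(X)=L_*(X),
\end{equation}
see \cite[Remark 5.4]{BSY}. In degree zero, for projective $X$, this is Saito's Hodge index theorem for intersection cohomology \cite{Saito1}. The full equality has been proved for finite quotients of smooth projective varieties \cite{CMSS}, for simplicial projective toric varieties \cite{MS}, and then for all rational homology manifolds \cite{FP,FPS}. Beyond that class it is known for special families, such as Schubert varieties in Grassmannians \cite{BSW}; see \cite{Aligholi} for recent work on symmetric products. The difficulty is that $L_*(X)$ records the signatures of fibres of continuous maps from $X$ to spheres. Such fibres are rarely algebraic, so Hodge theory does not apply to them. We prove the conjecture in general.

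\begin{introthm}\label{ThmA}
The equality \eqref{eq:conj} holds for every compact complex algebraic variety of pure dimension.
\end{introthm}

Since $IT_{1*}(X)$ is defined in the rational Chow groups, this has the following consequence.

\begin{introcor}
The Goresky--MacPherson L-classes of such a variety are classes of algebraic cycles with rational coefficients.
\end{introcor}

Our starting point is the comparison map $\tau$ from the K-theory to the L-theory of $C^*$-algebras, due to Land--Nikolaus and Land--Nikolaus--Schlichting \cite{LN,LNS}. Through $\tau$, the topological K-group $\K^0(X)$ acts on the L-theory of constructible complexes on $X$. Hence a self-dual complex $\cF$ has a signature $\sign(\cF,u)\in\Z$ with coefficients in any class $u\in\K^0(X)$, although $u$ need not come from a flat bundle. We define $L_*(\cF)\in H_{\mathrm{even}}(X;\Q)$ by
\[ \sign(\cF,u)=\langle \ch^{(2)}(u),L_*(\cF)\rangle, \qquad \ch^{(2)}=\textstyle\sum_j 2^j\ch_j .\]
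This is a hermitian form of the L-class of Cappell and Shaneson \cite{CS}. A Hodge module $\cM$, on the other hand, has a class $\dR(\cM)=\sum_p(-1)^p[\gr^p_F\mathrm{DR}(\cM)]$ in the Grothendieck group of coherent sheaves. Theorem~\ref{ThmA} is a special case of the next result, in which $\td_*$ is the Todd class of Baum, Fulton and MacPherson.

\begin{introthm}\label{ThmB}
Let $\cM$ be a polarised pure Hodge module on a compact complex algebraic variety $X$. For every $u\in \K^0(X)$ we have
\[ \sign(\cM,u)=\langle \ch(u),\td_*\dR(\cM)\rangle .\]
Equivalently, $L_*(\cM)$ is the Hirzebruch class $T_{1*}(\cM)$ of \cite{BSY}.
\end{introthm}

The main step is an index formula which involves no Hodge theory. Let $Y$ be a smooth projective variety and let $Y_1,\dots,Y_r$ be smooth, possibly disconnected divisors with normal crossings. Put $Y_I=\bigcap_{i\in I}Y_i$, so that $Y_\emptyset=Y$. Let a finite abelian group $G$ act on $Y$ preserving each $Y_i$, with quotient map $q\colon Y\to Y/G$. For a perverse sheaf $\cP$ which is unipotent along the divisors, we construct from its vanishing cycles a continuous vector bundle $\Phi_I\cP$ on the whole of $Y_I$. For a hermitian bundle $W$ with positive and negative parts $W_\pm$, write $s(W)=[W_+]-[W_-]$.

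\begin{introthm}\label{ThmC}
Let $\cP$ be a $G$-equivariant unipotent perverse sheaf on $Y$ with an invariant non-degenerate hermitian form. For every $u\in\K^0(Y/G)$ we have
\[ \sign\big((q_*\cP)^G,u\big)=\sum_I \ind^G\big(Y_I,\,s(\Phi_I\cP)\cdot q^*u\big),\]
where $\ind^G(Y_I,\xi)$ is the invariant part of the index of the signature operator of $Y_I$ twisted by $\xi$.
\end{introthm}

To prove this, we sheafify the L-theory spectrum of unipotent perverse sheaves. Locally, the only simple objects are the constant sheaves on the $Y_I$. By d\'evissage the sheaf of spectra splits into one summand for each $I$, even though $\cP$ itself may well be simple. We then identify the components of the class of $\cP$ by means of $\tau$.

\begin{intrormk}
Without divisors and group action, Theorem~\ref{ThmC} is the twisted signature formula of Atiyah, Lusztig and Meyer \cite{Atiyah,Lusztig,Meyer}. Our use of L-cohomology follows the L-theoretic approach to that formula, for which see \cite{RW}. Woolf showed that Witt groups of constructible sheaves form a homology theory \cite{Woolf}, and d\'evissage for global Witt groups of perverse sheaves is studied in \cite{CS,SW}. The compatibility of polarisations with direct images, which we use to reduce to normal crossings, is due to Fern\'andez de Bobadilla, Pallar\'es and Saito \cite{FPS}.
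\end{intrormk}

\subsection*{The signature operator}
Theorem~\ref{ThmB} is a singular counterpart of \cite[Proposition 8.3]{LNS}. That result compares the class $[D_M]\in\ku_n(M)$ of the signature operator of a manifold with its Sullivan--Ranicki class $\sigma_\C[M]$, up to $2$-power torsion. Problem 8.4 of loc.\ cit.\ asks whether the error vanishes. We show by a separate, short argument that it does.

\begin{introthm}\label{ThmD}
For every closed oriented smooth $n$-manifold $M$, we have $\tau_\C[D_M]=2^{\lfloor n/2\rfloor}\sigma_\C[M]$ in the connective L-homology group $\ell(\C)_n(M)$.
\end{introthm}

\section{Preliminaries}

We collect what we need about L-theory, constructible sheaves and Hodge modules, and fix our normalisations. All functors between categories of complexes are derived, and $\ii=\sqrt{-1}$.

\subsection{L-theory}
A \emph{category with duality} is a small $\C$-linear stable $\infty$-category with a conjugate-linear duality. For an exact category $\cA$ with such a duality we put $\L(\cA)=\L(\D^b(\cA))$. An exact functor from $\cA$ to a stable $\infty$-category extends uniquely to $\D^b(\cA)$ \cite[\S 7.4]{BCKW}, so it induces a map on L-theory if it preserves dualities. We use three facts.
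\begin{enumerate}
\item[(L1)] The homotopy groups of $\L$ are Balmer's Witt groups. The functor $\L$ preserves finite products and filtered colimits, and takes Verdier sequences to fibre sequences. It is lax symmetric monoidal, and so takes values in $\L(\C)$-modules. See \cite{CDH,Schlichting} and \cite[\S 2]{LNS}.
\item[(L2)] If $\cA$ is abelian and all its objects have finite length, the inclusion of the semisimple objects induces an equivalence on $\L$. Indeed, the odd groups vanish \cite[Proposition 5.2]{BW}, and the even ones are the classical Witt groups \cite{Balmer}, for which this is the d\'evissage theorem of \cite{QSS}.
\item[(L3)] For a unital complex $C^*$-algebra $A$, the map $\tau\colon\K_0(A)\to\L_0(A)$ which equips a module with a positive form is an isomorphism. Its inverse sends a form $W$ to $[W_+]-[W_-]$. Homotopy equivalences of $C^*$-algebras induce equivalences on $\L$. See \cite[Theorem B and Corollary 3.4]{LNS}.
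\end{enumerate}

\subsection{Sheaves of L-spectra}
By a \emph{space} we mean a compact subanalytic subset of some $\R^N$. Maps of spaces are continuous and subanalytic. Compact complex algebraic varieties are examples, as are quotients of closed real analytic manifolds by finite groups.

Let $\cA$ be a presheaf of categories with duality on the subanalytic open subsets of a space $X$. We write $\cL(\cA)$ for the sheaf of $\L(\C)$-modules on the topological space $X$ associated with $U\mapsto\L(\cA(U))$. By (L1), its stalks are the L-spectra of the categories of germs. As $X$ has finite covering dimension, equivalences of sheaves are detected on stalks \cite[\S 7.2]{HTT}.

Let $\D(X)$ be the category of bounded $\R$-constructible complexes of complex vector spaces, with the conjugate $\DD$ of Verdier duality. A \emph{hermitian complex} is an object with a non-degenerate hermitian form. For subanalytic open $U$, let $\D(U)$ be the Verdier quotient $\D(X)/\D(X\setminus U)$, which consists of the restrictions to $U$ of objects of $\D(X)$. We put $\cE_X=\cL(\D)$.

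\begin{Lemma}\label{lem:sheaf}
We have $\Gamma(X,\cE_X)\simeq\L(\D(X))$. For open $U\subseteq X$ we have $\Gamma_c(U,\cE_X)\simeq\colim_K\L(\D(K))$, where $K$ runs through the compact subanalytic subsets of $U$. For a map $f\colon X'\to X$, the direct image refines to an $\L(\C)$-linear map $f_*\cE_{X'}\to\cE_X$.
\end{Lemma}
\begin{proof}
The Verdier projections $\D(U\cup U')\to\D(U)$ and $\D(U')\to\D(U\cap U')$ have the same kernel, so $\L(\D(-))$ satisfies Mayer--Vietoris. Consequently
\[ K\longmapsto\colim_{U\supseteq K}\L(\D(U)) \]
is a sheaf on the compact subsets of $X$ in the sense of \cite[\S 7.3.4]{HTT}. By \cite[Theorem 7.3.4.9]{HTT} it comes from a sheaf on $X$, which is $\cE_X$ by comparison of stalks. Taking $K=X$ gives the first claim, and taking the fibre of the restriction from $X$ to $X\setminus U$ gives the second. For the last claim, note that $f_*$ commutes with $\DD$ and with restriction, and that the sets $f^{-1}(U)$ with $U\supseteq K$ are cofinal among the neighbourhoods of $f^{-1}(K)$.
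\end{proof}

The map to a point induces $\sign\colon\pi_0\Gamma(X,\cE_X)\to\L_0(\C)=\Z$, which sends a hermitian complex $\cF$ to the signature of $H^0(X,\cF)$. By the lemma, its restriction to $\pi_0\Gamma_c(U,\cE_X)$ depends only on $U$.

\subsection{Manifolds}\label{sec:mfd}
Let $Y$ be a closed oriented manifold of dimension $2d$. The signature operator twisted by $\xi\in\K^0(Y)$ has index
\[ \ind(Y,\xi)=\langle\ch^{(2)}(\xi)L(TY),[Y]\rangle. \]
If a finite group $G$ acts and $\xi\in\K^0_G(Y)$, we write $\ind^G(Y,\xi)$ for the multiplicity of the trivial representation in the index. If $Y$ is complex, the signature operator has the same equivariant symbol class as the Dolbeault operator twisted by $\lambda(Y)=\sum_p[\Omega^p_Y]$. For all this see \cite{AS}.

On an oriented $2d$-manifold, we let $\one_Y$ denote $\C_Y[d]$ with the Poincar\'e duality pairing multiplied by a fourth root of unity depending on $d$. We choose this root so that the pairing is hermitian and
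\begin{equation}\label{eq:twisted}
\sign(V\otimes\one_Y)=\ind(Y,s(V))
\end{equation}
for all closed $Y$ and all hermitian local systems $V$. This is possible by Hodge theory \cite{Lusztig,Meyer}, and \eqref{eq:twisted} then also holds equivariantly.

We fix a smooth projective curve $C$ and a polarised variation of Hodge structure $V_C$ on it such that $s(V_C)=m[\pt]$ with $m\neq0$. The first cohomology of a Kodaira fibration is an example \cite{Atiyah}. Since $\ind(C^d,s(V_C^{\boxtimes d}))=(2m)^d\neq0$, our normalisation is unique, and $\one_{Y\times Y'}=\one_Y\boxtimes\one_{Y'}$. For even $d$ it gives the usual intersection form.

\subsection{Hodge modules}
Hodge modules are algebraic with rational coefficients, as in \cite{Saito1,Saito2}. A polarised pure Hodge module is an orthogonal sum of modules with strict support. Each of these is the intersection complex $\IC(V)$ of a polarised variation of Hodge structure $V$ with quasi-unipotent local monodromy.

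The class $\dR$ is additive on complexes of mixed Hodge modules, commutes with projective direct images, and changes sign under the Tate twist. For smooth $Y$ we have $\dR(\Q_Y)=\lambda(Y)$. The class $T_{1*}(\cM)$ is obtained from $\td_*\dR(\cM)$ by dividing the component in $H_{2j}$ by $2^j$, and $IT_{1*}(X)=(-1)^{\dim X}T_{1*}(\IC_X)$. See \cite{BSY}.

We call a decreasing filtration $F$ on a hermitian vector space $(H,h)$ \emph{positive} if $h$ is non-degenerate on each $F^p$ and $(-1)^ph$ is positive definite on $F^p\cap(F^{p+1})^\perp$. For each weight $w$, fix a constant $c_w$ such that the Hodge filtration of every polarised Hodge structure $(H,S)$ of weight $w$ is positive for $h(v,v')=c_wS(v,\bar v')$. The same formula turns polarised variations into hermitian local systems and polarised Hodge modules into hermitian complexes. We ignore positive scalar factors. The second part of the next lemma is essentially \cite[Theorem 1]{FPS}.

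\begin{Lemma}\label{lem:push}
Let $\cM$ be a polarised pure Hodge module.
\begin{enumerate}
\item If $\cM=\IC(V)$ has support of dimension $d$, its hermitian form is generically that of $\pm V\otimes\one$, with a sign depending only on $d$.
\item Let $f$ be a projective morphism of compact varieties and let $\cM_j\subseteq\mathcal{H}^{-j}f_*\cM$ be the primitive part for a relatively ample class $l$. Then $\cM_j$ is a polarised pure Hodge module, and
\[ [f_*\cM]=\sum_k[\cM_{2k}] \ \text{ in } \L_0, \qquad f_*\dR(\cM)=\sum_k\dR(\cM_{2k}).\]
\end{enumerate}
\end{Lemma}
\begin{proof}
By Saito's direct image theorem \cite[Th\'eor\`eme 5.3.1]{Saito1}, the cohomology of $f_*\cM$ is the sum of the modules $l^a\cM_j$ with $0\le a\le j$. Moreover $S(-,l^j-)$ polarises $\cM_j$ up to a universal sign, which is $+1$ for $j=0$.

The sign in (1) is universal and depends at most on $d$ and the weight. We may therefore compute it for a constant variation $H$ on a smooth projective $Z$ with $H^d_{\mathrm{prim}}(Z)\ne0$. There it is determined by the condition that the Hodge filtration on $H\otimes H^d_{\mathrm{prim}}(Z)$ be positive. So it is independent of $H$, and by the Hodge--Riemann relations it is $+1$ for even $d$.

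In (2), the contribution of $\cM_j$ to $f_*\dR(\cM)$ is $(-1)^j\sum_{a=0}^j(-1)^a\dR(\cM_j)$, which gives the second formula. Since the perverse t-structure is self-dual, $f_*\cM$ is Witt equivalent to $\mathcal{H}^0f_*\cM$, which is the orthogonal sum of the $l^k\cM_{2k}$. The form on $l^k\cM_{2k}$ is that of $\cM_{2k}$ up to a sign depending at most on $k$ and the weight. A constant variation on $\mathbb{P}^{2k}$, mapped to a point, shows that this sign is $+1$.
\end{proof}

\section{Signatures with coefficients in a vector bundle}

In this section we define $\sign(\cF,u)$ and compute it for intersection complexes and for orbifolds.

Let a finite group $G$ act analytically on a closed manifold $Y$, or let $G$ be trivial and $Y$ any space. Let $q\colon Y\to X=Y/G$ be the quotient map. For $U\subseteq X$, let $\Loc^G_Y(U)$ and $\Vect^G_Y(U)$ be the exact categories of equivariant local systems and of equivariant continuous vector bundles on $q^{-1}(U)$.

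\begin{Lemma}\label{lem:flat}
The map $\cL(\Loc^G_Y)\to\cL(\Vect^G_Y)$ is an equivalence.
\end{Lemma}
\begin{proof}
The stalk of the source at $q(y)$ is $\L(\C G_y)$. The stalk of the target is the colimit of the spectra $\L(C(K)\rtimes G_y)$, where $K$ runs through compact neighbourhoods of $y$ that contract $G_y$-equivariantly to $y$. Now apply (L3).
\end{proof}

We write $\cR_Y$ for either sheaf. Equipping a bundle with a positive form defines a map
\[ \tau\colon\K^0_G(Y)\lto\pi_0\Gamma(X,\cR_Y), \]
and the class of any hermitian $G$-bundle $W$ is $\tau(s(W))$. For trivial $G$, the sheaf $\cR_X$ is constant with value $\L(\C)$, and we obtain the ring map $\K^0(X)\to\L(\C)^0(X)$ induced by $\tau_\C\colon\ku\to\L(\C)$. The ring $\L(\C)^0(X)$ acts on the sections of every sheaf of $\L(\C)$-modules on $X$. As $\cL(\Vect^G_Y)$ is a module over $\cL(\Vect_X)$, we have
\begin{equation}\label{eq:linear}
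\tau(q^*u\cdot\xi)=\tau(u)\cdot\tau(\xi)\qquad\text{for } u\in\K^0(X),\ \xi\in\K^0_G(Y).
\end{equation}

\begin{definition}
For a hermitian complex $\cF$ on $X$ and $u\in\K^0(X)$, we put $\sign(\cF,u)=\sign(\tau(u)\cdot[\cF])$.
\end{definition}

This number is additive in $u$ and in the Witt class of $\cF$. Let $\beta_j\in\widetilde\K^0(S^{2j})$ be the Bott class.

\begin{Prop}\label{prop:sign}
The twisted signature has the following properties.
\begin{enumerate}
\item $\sign(f_*\cF,u)=\sign(\cF,f^*u)$ for every map $f$.
\item $\sign(V\otimes\cF,u)=\sign(\cF,s(V)u)$ for every hermitian local system $V$.
\item $\sign(\cF\boxtimes\one_C,u\boxtimes[\pt])=2\sign(\cF,u)$.
\item Let $f\colon X\to S^{2j}$ be a map, $j\geq1$. Let $B$ be an open ball over which $f_*\cF$ is constant, and write $f_*\cF|_B=H\otimes\one_B$ for a hermitian complex of vector spaces $H$. Then $\sign(\cF,f^*\beta_j)=2^j\sign(H)$.
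\end{enumerate}
\end{Prop}
\begin{proof}
Part (1) follows from Lemma~\ref{lem:sheaf}. For (2), tensoring with $\cF$ gives an $\L(\C)$-linear map $\cL(\Loc_X)\to\cE_X$. It sends $1$ to $[\cF]$, and it sends $[V]=\tau(s(V))$ to $[V\otimes\cF]$. By (2) and (1), $m$ times the left side of (3) is $\sign(V_C\otimes\one_C)\sign(\cF,u)=2m\sign(\cF,u)$, which proves (3).

In (4), the class $\tau(\beta_j)$ vanishes on the complement of $B$, so it lifts to a section with compact support in $B$. Its product with a section of $\cE_{S^{2j}}$ therefore depends only on the restriction of that section to $B$. By (1) we get $\sign(\cF,f^*\beta_j)=a_j\sign(H)$, where $a_j=\sign(\one_{S^{2j}},\beta_j)$. Taking for $f$ a map $C^j\to S^{2j}$ of degree one and $\cF=\one_{C^j}$, we find $a_j=2^j$ by (3).
\end{proof}

\begin{Rmk}\label{rmk:stable}
Properties (3) and (4) determine $\sign(\cF,u)$. Indeed, the Chern character of $u\boxtimes[\pt]\in\K^0(X\times C^N)$ lies in degrees at least $2N$. For large $N$, Serre's theorem on rational cohomotopy shows that this class is a rational linear combination of classes $f^*\beta_j$.
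\end{Rmk}

\begin{Cor}\label{cor:GM}
Let $X$ be a compact complex algebraic variety of pure dimension, and give $\IC_X$ the hermitian form which extends $\one$ on the smooth locus. Then $\sign(\IC_X,u)=\langle\ch^{(2)}(u),L_*(X)\rangle$.
\end{Cor}
\begin{proof}
Since $L_*(X\times C)=L_*(X)\times[C]$, the right side also satisfies (3). So we may assume that $u=f^*\beta_j$, with $j$ in the stable range. By the definition of $L_*(X)$ in \cite{GM}, the right side is then $2^j$ times the intersection homology signature of a generic fibre of $f$. By (4), so is the left side. Here both are zero if the fibre has dimension $2$ modulo $4$, since the hermitian form then comes from a real skew-symmetric one.
\end{proof}

Now let $Y$ be a closed real analytic $G$-manifold of even dimension which is stably complex, that is, $TY\oplus\R^k$ is a complex $G$-bundle for some $k$. The functor $V\mapsto(q_*(V\otimes\one_Y))^G$ is exact and preserves dualities, so it induces a map $\Theta_Y\colon\cR_Y\to\cE_X$. We do not assume that the action is effective. The proof of the next result adapts the bordism approach to the $G$-signature theorem.

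\begin{Thm}\label{thm:orbifold}
If $G$ is abelian, then $\sign\Theta_Y(\tau\xi)=\ind^G(Y,\xi)$ for all $\xi\in\K^0_G(Y)$.
\end{Thm}
\begin{proof}
First let $\xi=\rho\cdot q^*u$ for a character $\rho$ of $G$ and $u\in\K^0(X)$. By \eqref{eq:linear}, the left side is $\sign((q_*(\rho\otimes\one_Y))^G,u)$. Both sides double when we replace $(Y,u)$ by $(Y\times C,u\boxtimes[\pt])$. By Remark~\ref{rmk:stable} we may thus assume that $u=f^*\beta_j$, and that $fq$ is analytic. A generic fibre $Y_0$ of $fq$ is a $G$-manifold with equivariantly trivial normal bundle. By Proposition~\ref{prop:sign}(4) and \eqref{eq:twisted}, the left side is $2^j\ind^G(Y_0,\rho)$. This equals the right side by the index theorem, since the signature symbol of $\R^{2j}$ is $2^j$ times the Dolbeault symbol.

For general $\xi$ we extend scalars to $\C$. Let $e_g\in R(G)\otimes\C$ be the characteristic function of $g\in G$. It suffices to treat $e_g\xi$ for each $g$. Put $Z=q(Y^g)$, and let $U$ be the image of an open invariant tubular neighbourhood of $Y^g$. We claim that both sides depend only on the $G$-manifold $q^{-1}(U)$ and on $e_g\xi|_{Y^g}$, and that they are additive for disjoint unions of these data. For the index this is the fixed point formula \cite{AS}. For the left side, consider
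\[ a=\prod_{\rho(g)\neq1}(1-\rho)\in R(G). \]
We have $a(g)\ne0$, while $a$ restricts to zero on every subgroup not containing $g$. Hence the telescope $\cR_Y[a^{-1}]$ has zero stalks outside $Z$. Compactly supported sections commute with filtered colimits, so the maps
\[ \Gamma_c(U,\cR_Y)\lto\Gamma(X,\cR_Y)\lto\Gamma(Z,\cR_Y) \]
induce isomorphisms on $e_g(\pi_0\otimes\C)$. The claim now follows from Lemma~\ref{lem:sheaf}.

By \cite{ASe}, we have $e_g(\K^0_G(Y^g)\otimes\C)=e_g\,q^*(\K^0(Z)\otimes\C)$. So we may assume that $e_g\xi|_{Y^g}=e_gq^*u$ for a vector bundle $u$ on $Z$, of some rank $n$. The boundary of the tubular neighbourhood is an odd-dimensional stably complex $G$-manifold without $g$-fixed points, and $u$ gives an invariant map from it to $\BU(n)$.

The bordism groups of such objects are torsion in odd degrees. To see this, filter them by isotropy groups as in \cite{Stong}. The relative groups are sums of even shifts of the groups
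\[ \Omega^U_*\big(B(G/H)\times\BU(k_1)\times\dots\times\BU(k_t)\times\BU(n)\big), \]
and these are rationally concentrated in even degrees.

Hence some positive number of copies of the closed tubular neighbourhood can be completed to a closed stably complex $G$-manifold $Y'$ without further $g$-fixed points, in such a way that $u$ extends to a bundle $u'$ on $Y'/G$. The manifolds and the gluing may be taken real analytic. By the claim, the assertion for $(Y,e_g\xi)$ is equivalent to that for $(Y',e_gq^*u')$. The latter follows from the first paragraph.
\end{proof}

\section{Proof of Theorem \ref{ThmC}}\label{sec:C}

Let $Y$, $Y_I$, $G$ and $q\colon Y\to X=Y/G$ be as in the introduction, and let $d=\dim_\C Y$. We put $Y_I^\circ=Y_I\setminus\bigcup_{i\notin I}Y_i$ and $Y^\circ=Y^\circ_\emptyset$.

\begin{definition}
A perverse sheaf on an open subset of $Y$ is \emph{unipotent} if it is locally an iterated extension of the sheaves $\C_{Y_I}[d-|I|]$. For $U\subseteq X$, we let $\Perv^G(U)$ be the abelian category of $G$-equivariant unipotent perverse sheaves on $q^{-1}(U)$.
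\end{definition}

Let $V$ be a local system on $Y^\circ$ with unipotent local monodromy, and let $j\colon Y^\circ\to Y$ be the inclusion. Then $j_!V[d]$ is unipotent, because $V$ is locally an iterated extension of constant sheaves. Hence so is its quotient $\IC(V)$.

There are exact, duality preserving functors $\iota_I\colon\Loc^G_{Y_I}\to\Perv^G$ given by $V\mapsto V\otimes\one_{Y_I}$. We regard each $\cR_{Y_I}$ as a sheaf on $X$.

\begin{Prop}\label{prop:devissage}
The functors $\iota_I$ induce an equivalence $\bigoplus_I\cR_{Y_I}\to\cL(\Perv^G)$.
\end{Prop}
\begin{proof}
The stalk of $\Perv^G$ at $q(y)$ is the category of germs of $G_y$-equivariant unipotent perverse sheaves at $y$. Its objects have finite length. Its semisimple objects are the sums of objects $\rho_I\otimes\C_{Y_I}[d-|I|]$, where $y\in Y_I$ and $\rho_I$ is a representation of $G_y$. These form the stalk of $\prod_I\Loc^G_{Y_I}$, so (L2) applies.
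\end{proof}

To invert this equivalence, we use a topological variant of Deligne's canonical extension. Let $W$ be a local system with unipotent local monodromy on the complement of a normal crossing divisor in a complex manifold. Consider a polydisc in which the divisor is $z_1\cdots z_k=0$, and write $z_i=e^{2\pi\ii t_i}$ with $t_i=x_i+\ii y_i$. Let $H$ be the space of multivalued flat sections. Let $N_i$ be the logarithms of the monodromies, with signs chosen so that the sections
\begin{equation}\label{eq:frames}
\exp\big(\textstyle\sum_it_iN_i\big)v \qquad\text{and}\qquad \exp\big(\textstyle\sum_ix_iN_i\big)v,\qquad v\in H,
\end{equation}
are single-valued. The sections on the left trivialise the canonical holomorphic extension $\overline W$. We use those on the right to trivialise a continuous extension $W^\tp$.

A change of coordinates changes each $x_i$ by a continuous function, so $W^\tp$ is well defined on the whole manifold. The functor $W\mapsto W^\tp$ is exact and natural for biholomorphisms. Since the $x_i$ are real, it commutes with the conjugate dual $(-)^\dagger$. In particular, a flat non-degenerate hermitian form on $W$ extends to a non-degenerate form on $W^\tp$.

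\begin{Lemma}\label{lem:Phi}
There are exact, duality preserving functors $\Phi_I\colon\Perv^G\to\Vect^G_{Y_I}$, compatible with restriction, such that $\Phi_I\iota_J=0$ for $J\neq I$ and $\Phi_I\iota_I$ sends a local system to its underlying bundle.
\end{Lemma}
\begin{proof}
Let $T_I$ be the conormal bundle of $Y_I$, which is a sum of line bundles indexed by $I$. Let $T_I^\circ$ consist of the covectors over $Y_I^\circ$ all of whose components are non-zero. It is the complement of a normal crossing divisor in $T_I$. Let $\mu_I\cP$ be the Sato microlocalisation \cite[\S 4.3]{KS} of $\cP$ along $Y_I$, restricted to $T_I^\circ$ and shifted by $|I|-d$.

For $J\ne I$ we have $\mu_I\iota_J=0$, because the conormal bundle of $Y_J$ does not meet $T_I^\circ$. Moreover, $\mu_I\iota_IV$ is the pullback of $V$. By induction on the local length, $\mu_I$ is thus an exact functor to local systems with unipotent local monodromy. We define $\Phi_I\cP$ to be the restriction of $(\mu_I\cP)^\tp$ to the zero section $Y_I\subseteq T_I$.

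Microlocalisation commutes with duality up to the antipodal map of $T_I$ \cite[Proposition 8.4.13]{KS}. That map fixes the zero section, so we obtain a natural isomorphism $\alpha_\cP\colon\Phi_I(\DD\cP)\to(\Phi_I\cP)^\dagger$. We rescale it by a constant depending only on $d$ and $|I|$ so that it is the evident isomorphism on the image of $\iota_I$.

It remains to arrange that $\alpha$ equals its transpose $\alpha'_\cP=(\alpha_{\DD\cP})^\dagger$. The two agree on the images of all the $\iota_J$. By the five lemma $\frac12(\alpha+\alpha')$ is therefore again an isomorphism, and we use it in place of $\alpha$. All these constructions are natural for local biholomorphisms preserving each $Y_i$. In particular, they apply to equivariant objects.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
By Lemmas \ref{lem:flat} and \ref{lem:Phi}, the functors $\Phi_I$ induce a left inverse, hence an inverse, of the equivalence in Proposition~\ref{prop:devissage}. Therefore
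\[ [\cP]=\sum_I\iota_I\,\tau\big(s(\Phi_I\cP)\big)\quad\text{in}\quad\pi_0\Gamma(X,\cL(\Perv^G)).\]
The functor $(q_*-)^G$ induces an $\L(\C)$-linear map $\cL(\Perv^G)\to\cE_X$. Its composite with $\iota_I$ is $\Theta_{Y_I}$ followed by the direct image along $Y_I/G\subseteq X$. Apply this map, multiply by $\tau(u)$ and use \eqref{eq:linear}. We get
\[ \sign\big((q_*\cP)^G,u\big)=\sum_I\sign\Theta_{Y_I}\big(\tau(s(\Phi_I\cP)\cdot q^*u)\big),\]
and Theorem~\ref{thm:orbifold} finishes the proof.
\end{proof}

\section{Proof of Theorems \ref{ThmA} \& \ref{ThmB}}

We keep the notation of Section~\ref{sec:C}. Let $(V,h)$ be a $G$-equivariant polarised variation of Hodge structure on $Y^\circ$ with unipotent local monodromy. We will compute both sides of Theorem~\ref{ThmB} for $(q_*\IC(V))^G$, and then reduce the general case to this one. We need the following results on degenerations, which we state in hermitian form.
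\begin{enumerate}
\item[(H1)] The Hodge filtration extends to a filtration $F$ of $\overline V$ by subbundles. For bounded $x_i$, the Hodge norm on $H$ agrees with a fixed norm up to factors polynomial in the $y_i$. See \cite{Schmid,CKS1}.
\item[(H2)] At a point of $Y_J^\circ$, the fibre $(\overline V,F,h,(N_j)_{j\in J})$ is a \emph{nilpotent orbit}: we have $N_jF^p\subseteq F^{p-1}$, and $\exp(\ii\sum y_jN_j)F$ is positive when all $y_j$ are large. For any nilpotent orbit, let $M$ be the monodromy filtration of $N=\sum N_j$. Then $F$ and a shift of $M$ define a mixed Hodge structure for which each $N_j$ has type $(-1,-1)$. On the primitive part of $\gr_k^M$, the filtration $F$ is positive for $h((\ii N)^k-,-)$. See \cite{Schmid,CK}.
\item[(H3)] If $(H,F,h,(N_j)_j)$ is a nilpotent orbit, then so is $(N_1H,N_1F,h_1,(N_j)_j)$, where $h_1(N_1v,N_1v')=h(\ii N_1v,v')$. This is the descent lemma of \cite{CKS2,KK}.
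\end{enumerate}

For $i\in I$, the operator $N_i$ acts on $\overline V|_{Y_I}$ as a multiple of the residue of the connection. We put $N_I=\prod_{i\in I}N_i$ and
\[ V_I=N_I\big(\overline V|_{Y_I}\big),\qquad F^pV_I=N_IF^p .\]
All subquotients of $\overline V|_{Y_I}$ that occur below are obtained by repeatedly taking kernels, images and cokernels of maps built from the $N_i$ with $i\in I$. These subquotients are filtered by subbundles on all of $Y_I$. Indeed, such a map $\phi$ is constant in the frame \eqref{eq:frames}, and on each fibre it is a morphism of mixed Hodge structures after a Tate twist, hence strict. So the rank of $\phi(F^p)=F^p\cap\operatorname{im}\phi$ is both lower and upper semicontinuous.

For an equivariant bundle $W$ filtered by subbundles, we write $\eta(W)=\sum_p(-1)^p[\gr_F^pW]$.

\begin{Lemma}\label{lem:freeze}
We have $s(V^\tp)=\eta(\overline V)$ in $\K^0_G(Y)$.
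\end{Lemma}
\begin{proof}
Choose invariant metrics on the line bundles $\mathcal{O}(Y_i)$, and let $\tilde y_i$ be $-\frac1{2\pi}$ times the logarithm of the norm of the canonical section. In a polydisc, $\tilde y_i-y_i$ extends smoothly across the divisor. For large $R$, the flat endomorphism $N_i$ of $V$ is defined wherever $\tilde y_i>R-1$, and these endomorphisms commute. So
\[ A_R=\exp\big(-\ii\textstyle\sum_i\max(\tilde y_i-R,0)N_i\big) \]
is an equivariant continuous automorphism of the bundle $V$. In a polydisc, the function $y_i'=y_i-\max(\tilde y_i-R,0)$ extends continuously across the divisor and is at most $R+O(1)$. By \eqref{eq:frames}, $A_R$ therefore extends to an isomorphism $\overline V\to V^\tp$.

It suffices to show that $A_RF$ is positive everywhere for large $R$, since $V^\tp$ is then an orthogonal sum of bundles isomorphic to $\gr_F^p\overline V$ on which $(-1)^ph$ is positive definite. We can check this on finitely many polydiscs, each relatively compact in a larger one.

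By (H1), the period map has the form $\exp(\sum t_iN_i)\Psi(z)$, with $\Psi$ holomorphic on the larger polydisc. Put $t_i'=x_i+\ii y_i'$, where $0\le x_i\le1$ is arbitrary if $z_i=0$. Let $z'$ be the point obtained from $z$ by replacing each $t_i$ with $t_i'$. Then $|z-z'|=O(e^{-2\pi R})$, so $\Psi(z)=g\Psi(z')$ for some $g\in\mathrm{GL}(H)$ with $\|g-1\|=O(e^{-2\pi R})$.

Write $b=\exp(\sum t_i'N_i)$. The filtration $A_RF$ at $z$ is $b\Psi(z)$, which is the image of the Hodge filtration $b\Psi(z')$ at $z'$ under $bgb^{-1}$. By (H1) and the nilpotence of the $N_i$, the Hodge norm of $bgb^{-1}-1$ at $z'$ is $O(R^ce^{-2\pi R})$ for some constant $c$. Positivity persists under automorphisms that are sufficiently close to the identity in the Hodge norm, with a bound depending only on the Hodge numbers. This proves the lemma.
\end{proof}

\begin{Prop}\label{prop:Lside}
There are signs $\epsilon_{d,k}$, depending only on $d$ and $k$, such that
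\[ s\big(\Phi_I\IC(V)\big)=\epsilon_{d,|I|}\,\eta(V_I)\quad\text{in}\quad\K^0_G(Y_I).\]
\end{Prop}
\begin{proof}
We first simplify the right side. By (H3), the fibres of $V_I$ over $Y_I^\circ$ are nilpotent orbits for the form
\[ h_I(N_Iv,N_Iv')=h(\ii^{|I|}N_Iv,v'). \]
Let $M$ be the monodromy filtration of $N=\sum_{i\in I}N_i$ on $V_I$, and let $\overline P_k\subseteq\gr^M_kV_I$ be the primitive part. By (H2), the $N_i$ with $i\in I$ act as zero on each $\gr_k^M$. So $\overline P_k$ inherits a logarithmic connection on $Y_I$ with nilpotent residues. It is the canonical extension of a variation $P_k$ on $Y_I^\circ$, polarised by $h_I((\ii N)^k-,-)$. The Lefschetz decomposition gives
\begin{equation}\label{eq:eta}
\eta(V_I)=\sum_k\sum_{a=0}^k(-1)^a\eta(\overline P_k)=\sum_k\eta(\overline P_{2k}).
\end{equation}

We turn to the left side. Let $\psi_IV$ be the local system induced by $V$ on the normal vectors to $Y_I^\circ$ all of whose components are non-zero. Inverting the components identifies this space with $T_I^\circ$. By the standard computation of vanishing cycles along normal crossings \cite{GGM}, we have $\mu_I(j_!V[d])\cong\psi_IV$ naturally, and the map to $\mu_I(j_*V[d])$ has kernel $\ker N_I$. As $\mu_I$ is exact, it follows that $\mu_I\IC(V)\cong N_I\psi_IV$. Its graded pieces for the monodromy filtration of $N$ are therefore the pullbacks of the local systems underlying $\gr^MV_I|_{Y_I^\circ}$.

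Next we identify the hermitian form at a point of $Y_I^\circ$. Germs of unipotent local systems $W$ at such a point correspond to finite length modules over $\C[[N_i:i\in I]]$. The map $j_!W[d]\to j_*W[d]=\DD(j_!W^\dagger[d])$ induces a pairing between the fibres of $\Phi_I(j_!W[d])$ and $\Phi_I(j_!W^\dagger[d])$. This pairing is natural in $W$. It is therefore the evaluation pairing composed with multiplication by a power series $\varphi$ which is independent of $W$. Since $\ker\varphi=\ker N_I$ on every $W$, the series $\varphi$ is $N_I$ times a unit.

Together with Lemma~\ref{lem:push}(1), this shows that the form on $\Phi_I\IC(V)$ is $h_I(\varphi_0-,-)$ for a unit $\varphi_0$ depending only on $d$ and $|I|$. On $\gr^M_0$ this unit acts by its constant term, which is real because both forms are hermitian. Let $\epsilon_{d,|I|}$ be its sign.

Since $(-)^\tp$ is exact, $M$ induces a filtration of $\Phi_I\IC(V)$ by subbundles on all of $Y_I$. As $N$ is skew-adjoint, $M_{-1}$ is isotropic with orthogonal complement $M_0$. So the class $s$ does not change when we pass to $\gr^M_0$. This bundle is the orthogonal sum of the $N^kP_{2k}^\tp$, and $h_I(N^kv,N^kv')=h_I((\ii N)^{2k}v,v')$. Hence
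\[ s\big(\Phi_I\IC(V)\big)=\epsilon_{d,|I|}\sum_ks(P_{2k}^\tp).\]
Now apply Lemma~\ref{lem:freeze} to the variations $P_{2k}$ on $Y_I^\circ\subseteq Y_I$, and use \eqref{eq:eta}.
\end{proof}

\begin{Prop}\label{prop:Kside}
In the Grothendieck group of $G$-equivariant coherent sheaves on $Y$, we have
\[ \dR(\IC(V))=\sum_I(-1)^{d-|I|}\,\eta(V_I)\cdot\lambda(Y_I).\]
\end{Prop}
\begin{proof}
Let $j_J\colon Y_J^\circ\to Y$ be the inclusion and put $\cM=\IC(V)[-d]$. The localisation triangles give $[\cM]=\sum_J[j_{J!}j_J^*\cM]$ in the Grothendieck group of equivariant mixed Hodge modules.

Restriction to a divisor is computed by the canonical map from unipotent nearby cycles to vanishing cycles \cite[2.24]{Saito2}. For an intersection complex along normal crossings, this gives the complex of \cite{CKS2,KK}; see \cite[\S 3]{Saito2}. That is, after a choice of local equations, $j_J^*\cM$ is represented by the complex of variations of mixed Hodge structure
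\[ \overline V|_{Y_J^\circ}\lto\bigoplus_{I\subseteq J,\,|I|=1}V_I|_{Y_J^\circ}\lto\bigoplus_{I\subseteq J,\,|I|=2}V_I|_{Y_J^\circ}\lto\cdots \]
with differentials $\pm N_j$. A change of equations acts by an exponential of the $N_j$ with $j\in J$, hence trivially on the weight graded pieces. So the resulting isomorphisms on weight graded cohomology glue, and they are equivariant.

Let $W$ be a pure variation on $Y_J^\circ$ with unipotent local monodromy, and let $E=Y_J\setminus Y_J^\circ$. By \cite[3.11]{Saito2}, the filtered de Rham complex of $j_{J!}W$ is naturally quasi-isomorphic to $\overline W\otimes\Omega^\bullet_{Y_J}(\log E)(-E)$. Hence $\dR(j_{J!}W)=\eta(\overline W)\cdot\dR(j_{J!}\Q)$, where the product is formed on $Y_J$.

We apply this to the weight graded pieces of $V_I|_{Y_J^\circ}$, whose canonical extensions are the corresponding subquotients of $V_I|_{Y_J}$. This gives
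\[ \dR(\cM)=\sum_I(-1)^{|I|}\eta(V_I)\cdot\sum_{J\supseteq I}\dR(j_{J!}\Q).\]
The inner sum, formed on $Y_I$, is $\dR(\Q_{Y_I})=\lambda(Y_I)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Let $\delta(\cM,u)$ be the left side minus the right side. For projective $f$, Lemma~\ref{lem:push}(2), Proposition~\ref{prop:sign}(1) and the covariance of $\td_*$ give
\begin{equation}\label{eq:delta}
\delta(\cM,f^*u)=\sum_k\delta(\cM_{2k},u).
\end{equation}
Over a point, $\delta$ vanishes by our choice of hermitian forms. So $\delta(\cM,1)=0$ on every projective variety.

\emph{Step 1: the modules $(q_*\IC(V))^G$.} The class $\dR$ commutes with $(q_*-)^G$. For an equivariant algebraic bundle $W$ on $Y_I$, the Lefschetz--Riemann--Roch theorem \cite{BFQ} and the fixed point formula \cite{AS} give
\[ \big\langle\ch(u),\td_*\big(q_*(W\cdot\lambda(Y_I))\big)^G\big\rangle=\ind^G(Y_I,W\cdot q^*u).\]
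Combining this with Theorem~\ref{ThmC} and Propositions \ref{prop:Lside} and \ref{prop:Kside}, we find
\begin{equation}\label{eq:difference}
\delta\big((q_*\IC(V))^G,u\big)=\sum_I\big(\epsilon_{d,|I|}-(-1)^{d-|I|}\big)\ind^G\big(Y_I,\eta(V_I)\cdot q^*u\big).
\end{equation}

We show by induction on $k\le d$ that $\epsilon_{d,k}=(-1)^{d-k}$. Let $C'$ be the modular curve $X(3)$, and let $V'$ be the first cohomology of its universal elliptic curve. At each of the four cusps the monodromy is unipotent, and $NV'$ is a line with $\eta(NV')=-1$. Take
\[ Y=(C')^k\times C^{d-k},\qquad V=(V')^{\boxtimes k}\boxtimes V_C^{\boxtimes(d-k)},\qquad G=1,\qquad u=1,\]
and let $Y_i$ be the locus where the $i$-th coordinate is a cusp, for $1\le i\le k$. The left side of \eqref{eq:difference} vanishes, and by induction so do the terms with $|I|<k$. The index in the remaining term is $(-4)^k(2m)^{d-k}\ne0$. This proves the claim, so \eqref{eq:difference} always vanishes.

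\emph{Step 2: normal crossings.} Let $X$ be smooth and projective, and let $\cM=\IC(V)$ for a variation $V$ on the complement of a simple normal crossing divisor. The local monodromy of $V$ is quasi-unipotent. By Kawamata's covering lemma \cite[Theorem 1-1-1]{KMM}, there is a finite Kummer cover $q\colon Y\to X$, with abelian group $G$, which has three properties: $Y$ is smooth, the reduced preimages of the components of the divisor are smooth and cross normally, and $q^*V$ has unipotent local monodromy. Since $q$ is finite, $\cM=(q_*\IC(q^*V))^G$. So $\delta(\cM,u)=0$ by Step 1.

\emph{Step 3: the general case.} We use induction on the dimension of the support, and may assume that $\cM=\IC(V)$ has strict support $Z\subseteq X$. By Chow's lemma and resolution of singularities, there is a birational morphism $f\colon Z'\to Z$ with $Z'$ smooth and projective, such that $V$ is defined outside a simple normal crossing divisor of $Z'$. Let $\cM'$ be the intersection complex of $V$ on $Z'$.

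The primitive part $\cM'_0$ is the orthogonal sum of $\cM$ and of modules with support of smaller dimension, and the $\cM'_j$ with $j>0$ have support of smaller dimension. By \eqref{eq:delta}, the inductive hypothesis and Step 2, we conclude that $\delta(\cM,u)=\delta(\cM',f^*u)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Let $d=\dim_\C X$. Since $\Phi_\emptyset(\one_Y)$ is the trivial positive line, the sign in Lemma~\ref{lem:push}(1) is $\epsilon_{d,0}=(-1)^d$. So the form on the polarised Hodge module $\IC_X$ is $(-1)^d$ times the form in Corollary~\ref{cor:GM}. That corollary and Theorem~\ref{ThmB} give
\[ \langle\ch^{(2)}(u),L_*(X)\rangle=(-1)^d\langle\ch^{(2)}(u),T_{1*}(\IC_X)\rangle=\langle\ch^{(2)}(u),IT_{1*}(X)\rangle \]
for all $u\in\K^0(X)$. Both homology classes lie in even degrees, and the classes $\ch^{(2)}(u)$ span $H^{\mathrm{even}}(X;\Q)$. The theorem follows.
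\end{proof}

\section{Further remarks}

Theorems \ref{ThmA}--\ref{ThmC} concern characteristic numbers. They say nothing about torsion in K- or L-homology, and the proof of Theorem~\ref{thm:orbifold} is rational in nature. For manifolds, however, the torsion can be controlled directly.

\begin{proof}[Proof of Theorem \ref{ThmD}]
Let $k=\lfloor n/2\rfloor$, and let $T$ be the Thom spectrum of $\R^n-\gamma_n$ over $\BSO(n)$. The Pontryagin--Thom construction gives a class $\alpha_M\in T_n(M)$ which lifts $[M]\in\mathrm{MSO}_n(M)$. The K-homology class of an elliptic operator is Poincar\'e dual to its symbol, and the symbol of $D_M$ is associated with the oriented frame bundle. So there is a map $v\colon T\to\mathrm{KU}$, independent of $M$, with $v(\alpha_M)=[D_M]$. It lifts to $\ku$ because $T$ is connective. Put
\[ \delta=\tau_\C v-2^k\sigma_\C\colon T\lto\ell(\C). \]
By \cite[Proposition 8.3]{LNS}, the class $\delta(\alpha_M)$ is always $2$-power torsion, so we may localise at $2$.

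The spectrum $\ell(\C)_{(2)}$ is a module over $\mathrm{MSO}_{(2)}$, and hence a product of Eilenberg--Mac\,Lane spectra. By the Thom isomorphism, $\delta$ is thus a sequence of classes $\delta_j\in H^{2j}(\BSO(n);\Z_{(2)})$, and $\delta(\alpha_M)$ has the components $\delta_j(TM)\cap[M]$. Rational characteristic classes of degree at most $n$ are detected by closed oriented $n$-manifolds. Therefore $\delta_j$ is torsion for $2j\le n$. In particular $\delta_0=0$, so $v$ has degree $2^k$ on the bottom cell. This settles the case $n\le1$.

Now let $n\geq2$. All torsion in $H^*(\BSO(n);\Z)$ has order two, so it suffices to show that $\delta$ vanishes modulo $2$. This is clear for $2^k\sigma_\C$. The map $\tau_\C$ sends the Bott element $\beta$ to twice a generator of $\L_2(\C)$ \cite[Lemma 4.9]{LN}, and $\pi_3(\ell(\C)/2)=0$. So the $\ku$-linear map $\ku\to\ell(\C)/2$ factors through $\ku/(2,\beta)=H\mathbb{F}_2$. The composite $T\to\ku\to H\mathbb{F}_2$ is the degree of $v$ on the bottom cell modulo $2$, which is zero. Hence $\tau_\C v$ vanishes modulo $2$ as well.
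\end{proof}

\end{document}
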